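\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\wave}{e^{it\sqrt{-\Delta}}}

\begin{document}

\title[The lossless range for the wave equation]{The sharp lossless range for fractal estimates of the wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $d\ge 5$, solutions of the wave equation in $\R^{d+1}$ obey a lossless $L^2$ estimate against $\alpha$-dimensional measures exactly when $\alpha\le\frac{d+1}{2}$. This is one full dimension beyond the range given by stationary phase. The proof rests on an incidence bound for light planks.
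\end{abstract}

\maketitle

\section{Introduction}

\noindent Let
\[
\wave f(x)=(2\pi)^{-d/2}\int e^{i(x\cdot\xi+t|\xi|)}\widehat f(\xi)\,d\xi
\]
be the half-wave evolution of a function $f$ on $\R^d$. Call a measure $\mu$ on $\R^{d+1}$ \emph{$\alpha$-dimensional} if $\mu(B(z,r))\le r^\alpha$ for all $z$ and all $r\ge1$. This paper concerns $\bar a_d(\alpha)$, the infimum of the exponents $a$ for which
\begin{equation}\label{main}
\int_{B^{d+1}(0,R)}|\wave f|^2\,d\mu\lessapprox R^{a}\|f\|_{L^2}^2,\qquad {\rm supp}\,\widehat f\subset\{1\le|\xi|\le2\},
\end{equation}
holds for all such $\mu$ and all $R>1$. The symbol $\lessapprox$ allows a factor $C_\e R^\e$ for every $\e>0$, and $\lesssim$ allows a constant. A point mass shows that $\bar a_d(\alpha)\ge0$. We call the estimate \emph{lossless} when $\bar a_d(\alpha)=0$.

The problem goes back to Wolff \cite{W1}. It controls the wave maximal function on fractal sets, and it is dual to Fourier decay on the truncated cone $\Gamma^d$. To be precise, put $c_\alpha(\nu)=\sup_{z,\,r>0}r^{-\alpha}\nu(B(z,r))$, and let $\beta(\alpha,\Gamma^d)$ be the supremum of the $\beta$ such that
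\[
\int_{\Gamma^d}|\widehat\nu(R\zeta)|^2\,d\sigma(\zeta)\lesssim R^{-\beta}\|\nu\|\,c_\alpha(\nu)
\]
for all measures $\nu$ on the unit ball. Then $\beta(\alpha,\Gamma^d)=\alpha-\bar a_d(\alpha)$; see \cite[Section 2]{DHL}.

The exponent was found by Erdo\u{g}an \cite{Er} for $d=2$ and by Cho--Ham--Lee \cite{CHL} for $d=3$. In every dimension, stationary phase and an argument of Mattila \cite{Ma} show that \eqref{main} is lossless for $\alpha\le\frac{d-1}2$; see \cite[Appendix B]{Ro}. Upper bounds for larger $\alpha$ are due to Cho--Ham--Lee, Harris \cite{H1,H2} and Du--Harris--Li \cite{DHL}. At $\alpha=\frac{d+1}2$ the best of them is $\bar a_d(\alpha)\le\frac12$.

Lower bounds in high dimensions come from lattice examples \cite{BBCRV,H1}. Du--Kim--Wang--Zhang \cite{DKWZ} observed, for the Schr\"odinger maximal function, that such examples improve if they are built in an intermediate dimension and then fattened. The idea was carried to Fourier decay in \cite{Du} and to the cone in \cite[Proposition 2.4]{DHL}. For $d\ge5$, all known lower bounds vanish when $\alpha\le\frac{d+1}2$.

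For the Schr\"odinger equation, the lossless range ends exactly where stationary phase stops working \cite{BBCRV}. We show that the wave equation behaves differently: its lossless range extends all the way to the lattice examples.

\begin{theorem}\label{thm}
Let $d\ge5$ and $0<\alpha\le d+1$. Then
\[
\bar a_d(\alpha)\le\max\Big\{0,\ \alpha-\frac{d+1}2\Big\},
\]
and $\bar a_d(\alpha)=0$ if and only if $\alpha\le\frac{d+1}2$.
\end{theorem}

Let $\mathcal D_d(s)$ be the supremum, over $f\in H^s(\R^d)$, of the Hausdorff dimension of the set where $\wave f$ fails to converge to $f$ as $t\to0$. The standard reductions in \cite[Section 2]{DHL}, together with the known bound $\mathcal D_d(s)\ge d-2s$, give the following.

\begin{corollary}\label{cor}
Let $d\ge5$.
\begin{enumerate}
\item $\beta(\alpha,\Gamma^d)=\alpha$ if and only if $\alpha\le\frac{d+1}2$.
\item If $\alpha\le\frac{d+1}2$ and $s>\frac{d-\alpha}2$, then for all measures $\nu$ on $B^d(0,1)$,
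\[
\Big\|\sup_{0<t<1}|\wave f|\Big\|_{L^2(\nu)}\lesssim c_\alpha(\nu)^{1/2}\|f\|_{H^s}.
\]
\item $\mathcal D_d(s)=d-2s$ for $\frac{d-1}4<s\le\frac d2$.
\end{enumerate}
\end{corollary}

\begin{remark}
Part (3) proves the conjecture of Barcel\'o--Bennett--Carbery--Rogers \cite{BBCR,HKL} for $s>\frac{d-1}4$. It was known for $s\ge\frac{d+1}4$. We do not determine $\bar a_d(\alpha)$ for $\frac{d+1}2<\alpha<d$, where a gap remains between the upper bounds and the examples of \cite{DHL}.
\end{remark}

The proof uses neither decoupling nor polynomial partitioning. Wolff's two-ends argument \cite{W2} reduces \eqref{main} to an incidence bound for points and planks; compare Wang--Wu \cite{WW}. We then record the entropy of a configuration on planks of every size and eccentricity. Such Lipschitz functions of the scales were used by Keleti--Shmerkin \cite{KS}, and on anisotropic boxes by Cohen--Pohoata--Zakharov \cite{CPZ}. At almost every size and eccentricity the configuration looks like a product. There the planar projection theorem of Ren--Wang \cite{RW}, which builds on Orponen--Shmerkin \cite{OS}, constrains its dimensions. This local step is a relative of the distance theorem of Shmerkin--Wang \cite{SW} for regular sets. An integration by parts in the plane of scales turns the local constraints into the global bound.

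\section{An incidence bound that proves Theorem \ref{thm}}

Put $n=d-1\ge4$. Except at the end of this section, we fix
\[
\alpha=\frac{d+1}2=\frac n2+1 .
\]
After a finite decomposition and a linear change of variables, the relevant piece of the cone consists of points $\sigma(1,\xi,|\xi|^2)$ with $\sigma\sim1$ and $\xi\in B^n(0,\frac12)$. Write $z=(y,x,t)\in\R\times\R^n\times\R$ for the dual variables, and set
\[
y_\xi=y+x\cdot\xi+t|\xi|^2,\qquad x_\xi=x+2t\xi .
\]
These are constant on light rays with direction $(|\xi|^2,-2\xi,1)$, and
\begin{equation}\label{shift}
y_{\xi+e}=y_\xi+x_\xi\cdot e+t|e|^2,\qquad x_{\xi+e}=x_\xi+2te .
\end{equation}
Given $R$ and $\e$, a \emph{plank} is a nonempty set
\[
P=\{z\in B(0,R):\ |y_{\xi_P}-y_P|\le R^\e,\ |x_{\xi_P}-x_P|\le R^{1/2+\e}\},
\]
indexed by $(\xi_P,y_P,x_P)\in R^{-1/2}\Z^n\times\Z\times R^{1/2}\Z^n$ with $|\xi_P|\le1$.

\begin{proposition}\label{inc}
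There is a constant $C_n$ with the following property. Let $0<\kappa<\frac14$ and $\lambda>0$, and let $\e$ and $1/R$ be sufficiently small in terms of $\kappa,\lambda$. Suppose that $X\subset B(0,R)$ has at most one point in each unit lattice cube, and that $\#(X\cap B(z,r))\le\gamma r^\alpha$ for all $z$ and $r\ge1$. Let $\PP$ be a set of planks, and let $\cI$ be a set of pairs $(z,P)\in X\times\PP$ with $z\in P$. Assume that
\begin{equation}\label{twoends}
\#\{z\in Q:(z,P)\in\cI\}\le R^{-\lambda}\,\frac{\#\cI}{\#\PP}
\end{equation}
for every $P\in\PP$ and every lattice cube $Q$ of side $R^{1-\kappa}$. Then
\[
(\#\cI)^2\le R^{C_n\kappa}\,\gamma R^{n/2}\,\#X\,\#\PP .
\]
\end{proposition}

The proposition is proved in Sections \ref{sec:local} and \ref{sec:global}.

\begin{proof}[Proof of Theorem \ref{thm}]
Write $\bar a=\bar a_d(\alpha)$, and let $\|f\|_2=1$. We use the standard wave packet decomposition; see \cite{OW} or \cite[Section 3]{DHL}. On $B(0,R)$, up to negligible errors, the solution equals $\sum_Pc_Pg_P$, where
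\[
\sum_P|c_P|^2\lesssim1,\qquad |g_P|\lesssim R^{-n/4}\mathbf 1_P .
\]
Every partial sum is a solution with frequencies of size $\sim1$, and its data has $L^2$ norm $\lesssim(\sum|c_P|^2)^{1/2}$, where the sum runs over the same planks.

Pigeonhole in $|c_P|$, in the $\mu$-measure of unit cubes, and in the size of the solution. This gives a set $\PP$ of planks with $|c_P|\sim c\lesssim(\#\PP)^{-1/2}$, a set $X$ with at most one point in each unit lattice cube, and numbers $m,\Lambda\ge R^{-10n}$ with the following properties. The measure $m\sum_{z\in X}\delta_z$ is $\alpha$-dimensional up to a constant, $|\sum_{P\in\PP}c_Pg_P|\ge\Lambda$ on $X$, and
\[
\int_{B(0,R)}|\wave f|^2d\mu\lessapprox1+m\Lambda^2\#X .
\]

Sort the pairs $(P,Q)$ by the dyadic size $N\ge1$ of $\#(X\cap P\cap Q)$. Let $g_{N,Q}$ be the sum of $c_Pg_P$ over those $P\in\PP$ for which $(P,Q)$ is in class $N$. For some $N$, we have $|g_{N,Q}(z)|\gtrapprox\Lambda$ at $\gtrapprox\#X$ points $z\in X$, where $Q$ is the cube containing $z$. Let $L$ be the number of pairs in this class.

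Suppose first that $L\le R^{2\lambda}\#\PP$. Applying the definition of $\bar a$ on each $Q$, we get
\[
m\Lambda^2\#X\lessapprox\sum_Q\sum_{z\in X\cap Q}m|g_{N,Q}(z)|^2\lessapprox R^{(1-\kappa)\bar a}c^2L\lesssim R^{(1-\kappa)\bar a+2\lambda}.
\]
Otherwise, let $\cI$ consist of the pairs $(z,P)$ with $z\in X\cap P\cap Q$ and $(P,Q)$ in class $N$. Then $\#\cI\ge NL$, so \eqref{twoends} holds for large $R$. The triangle inequality gives $\Lambda\#X\lessapprox cR^{-n/4}\#\cI$. Proposition \ref{inc} with $\gamma\sim1/m$ now gives
\[
m\Lambda^2\#X\lessapprox\frac{m\,(\#\cI)^2}{R^{n/2}\,\#X\,\#\PP}\lesssim R^{C_n\kappa}.
\]
Hence $\bar a\le\max\{(1-\kappa)\bar a+2\lambda,\ C_n\kappa\}$. Letting $\lambda\to0$ and then $\kappa\to0$, we obtain $\bar a=0$.

Now let $\alpha$ be arbitrary. If $\alpha\le\frac{d+1}2$, an $\alpha$-dimensional measure is also $\frac{d+1}2$-dimensional. If $\alpha>\frac{d+1}2$, the same is true after restricting it to $B(0,R)$ and multiplying by $R^{(d+1)/2-\alpha}$. This proves the upper bound.

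For completeness we recall the lattice example; compare \cite[Proposition 5.5]{H1}. We use the original coordinates and assume $\frac{d+1}2<\alpha<d+1$. Let $q=R^{1-\alpha/(d+1)}$ be an integer. There are $\sim q^{d-1}$ points $k\in\Z^d$ with $|k|\in\Z\cap(q,2q)$, by the classical count of representations as a sum of $d\ge5$ squares. Let $\widehat f=\mathbf 1_\Omega$, where $\Omega$ is the union of the balls $B(k/q,\frac1{100R})$. Let $\mu$ be a small multiple of counting measure on $2\pi q\Z^{d+1}\cap B(0,R)$. Then $\mu$ is $\alpha$-dimensional and $|\wave f|\gtrsim|\Omega|$ on its support. Thus
\[
\|f\|_2^{-2}\int|\wave f|^2d\mu\gtrsim|\Omega|(R/q)^{d+1}\sim R/q^2,
\]
and $\bar a_d(\alpha)\ge\frac{2\alpha-d-1}{d+1}>0$. The case $\alpha=d+1$ follows by monotonicity.
\end{proof}

\section{A local inequality}\label{sec:local}

\subsection*{Entropy}
We work with sequences of finite probability spaces indexed by $\delta\to0$, and we pass to subsequences freely. Random variables take at most $\delta^{-O(1)}$ values. If $H$ denotes Shannon entropy, put
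\[
h(U)=\lim\frac{H(U)}{\log(1/\delta)}.
\]
The conditional entropy $h(U\mid V)$ and the mutual information $I(U;V\mid W)$ are defined from $h$ by the usual formulas, and they obey the Shannon inequalities.

We say that $U$ \emph{determines} $V$ if each value of $U$ is compatible with at most $\delta^{-o(1)}$ values of $V$. Two variables are \emph{equivalent} if each determines the other. \emph{Typical} means outside an event of probability $o(1)$. For a real or vector variable $A$, we write $[A]_s$ for its coordinatewise rounding to $\delta^s\Z$.

Call $U$ \emph{uniform} if it takes at most $\delta^{-h(U)-o(1)}$ values, each with probability at most $\delta^{h(U)-o(1)}$. We need three facts.
\begin{enumerate}
\item[(E1)] Any countable family of variables becomes uniform after conditioning on a suitable event of probability $\delta^{o(1)}$. Conditioning on any event of probability $\delta^{o(1)}$ keeps a uniform variable uniform, with the same $h$.
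\item[(E2)] If $V$ and $(U,V)$ are uniform, then given a typical value of $V$, the variable $U$ is uniform with entropy $h(U\mid V)$. This holds for countably many $U$ at once.
\item[(E3)] If $I(U;V\mid W)=0$, then for typical $(V,W)$, the set of values of $U$ compatible with $(V,W)$ has probability $\delta^{o(1)}$ given $W$.
\end{enumerate}
For (E1), pigeonhole the dyadic size of the probability of the value taken by each of the first $N$ variables, and let $N\to\infty$ slowly. Fact (E2) is Markov's inequality. For (E3), if $p$ is the probability in question, then Jensen's inequality bounds the mean of $\log(1/p)$ by the Shannon mutual information, and Markov's inequality applies.

By (E1) we always assume that the variables under discussion, their roundings, and all finite tuples of these are uniform. It suffices to arrange this for rational values of the parameters, since $h([A]_s)$ is Lipschitz in $s$ and $[A]_s$ lies between roundings with nearby rational parameters.

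\subsection*{The planar input}
We use the following form of \cite[Theorem 4.1]{RW}; see also \cite[Theorem 5.4]{OSS}.

\begin{theorem}[Ren--Wang]\label{RW}
Let $0<\sigma\le1$, $0<\tau\le2$ and $\e>0$. There is $\eta>0$ such that the following holds for small $\rho$. Let $\mu$ and $\nu$ be probability measures on $[-1,1]^2$ and $[-1,1]$ with
\[
\mu(B(p,r))\le\rho^{-\eta}r^\tau,\qquad\nu(B(c,r))\le\rho^{-\eta}r^\sigma\qquad(\rho\le r\le1).
\]
Then there is $c\in{\rm supp}\,\nu$ such that, for every $E$ with $\mu(E)\ge\rho^\eta$, at least $\rho^{-\min\{\tau,(\sigma+\tau)/2,1\}+\e}$ intervals of length $\rho$ are needed to cover $\{a+cb:(a,b)\in E\}$.
\end{theorem}

The theorem in \cite{RW} is stated for tubes. If every $c$ had a bad set $E_c$, then after pigeonholing, the $\rho$-tubes covering the sets $E_c$ in the directions $c$ would violate it.

\begin{lemma}\label{planar}
Let $A,B,C$ be real variables of size at most $\delta^{-o(1)}$, and let $C$ be a function of a variable $\Xi$. Let $\sigma,\tau>0$. Suppose that for small $r>0$ we have $I([A]_r,[B]_r;\Xi\mid\cF)=0$ and
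\[
h([A]_r,[B]_r\mid\cF)\ge\tau r-o(r),\qquad h([C]_r\mid\cF)\ge\sigma r-o(r).
\]
Then, as $r\to0$,
\[
h([A+CB]_r\mid\Xi,\cF)\ge\min\Big\{\tau,\frac{\sigma+\tau}2,1\Big\}\,r-o(r).
\]
\end{lemma}

\begin{proof}
Rescaling by factors $\delta^{o(1)}$, we may assume that $|A|,|B|,|C|\le1$. Given $\e$, take $\eta$ from Theorem \ref{RW}. Fix $r$ so small that the error terms in the hypotheses are at most $\eta r/2$ on $(0,r]$, and put $\rho=\delta^r$.

Condition on a typical value of $\cF$. Let $\mu$ be the law of $([A]_r,[B]_r)$, and let $\nu$ be the law of $C$ given that $\Xi$ is typical. By (E2), they satisfy the hypotheses of Theorem \ref{RW}. The resulting $c$ comes from a typical value of $\Xi$. The set $E$ of points compatible with this value has $\mu(E)\ge\delta^{o(1)}$, by (E3). By (E2), its projection is covered by $\delta^{-h([A+CB]_r\mid\Xi,\cF)-o(1)}$ intervals of length $\rho$. The claim follows.
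\end{proof}

\subsection*{Product configurations}

\begin{proposition}\label{local}
Let $n\ge4$. Let $z=(y,x,t)\in\delta\Z^{n+2}$ and $\xi\in\delta\Z^n$ be bounded random variables. Suppose that there are constants $Y,S,T,F$ such that for all $i,j,k,m\in[0,1]$,
\begin{gather}
I(z;\xi)=0,\qquad h([\xi]_i)=Fi,\label{hypa}\\
h([y_\xi]_j,[x_\xi]_k,[t]_m\mid\xi)=Yj+Sk+Tm.\label{hypb}
\end{gather}
Then the following hold.
\begin{enumerate}
\item[(i)] If $T>0$, then $F\le S$.
\item[(ii)] If $Y<1$, then $F+S\le n$.
\item[(iii)] If $T>0$ and $Y<1$, then $F+T+(1-Y)\le n/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Below, $y_\xi$ and $x_\xi$ are rounded to $\delta\Z$, and ``independent'' means that $I=0$. By \eqref{hypb}, the variables $y_\xi,x_\xi,t$ are independent given $\xi$. Together with \eqref{hypa}, this shows that $t$ is independent of $(x_\xi,\xi)$, that $y_\xi$ is independent of $(x,t)$ given $\xi$, and that
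\begin{equation}\label{marg}
\begin{gathered}
h([t]_s)=Ts,\qquad h([x]_s\mid t)=Ss,\\
h([x]_s,[t]_s)=(S+T)s,\qquad h([z]_s)=(Y+S+T)s.
\end{gathered}
\end{equation}

A \emph{frame} consists of a number $\theta\in(0,1]$ and bounded nonrandom vectors $\omega_0,e_1,\dots,e_k\in\R^n$, depending on $\delta$, such that $|e_1\wedge\dots\wedge e_k|\ge\delta^{o(1)}$ and
\[
\xi=\omega_0+\zeta^1e_1+\dots+\zeta^ke_k+O(\delta^\theta).
\]
Here the $\zeta^l$ are defined by orthogonal projection, so they are functions of $\xi$ of size at most $\delta^{-o(1)}$. Write $x^l=x\cdot e_l$ and $\xi^l=\xi\cdot e_l$. For $0\le s\le\theta$ define
\begin{gather*}
a_l(s)=h([x^l]_s\mid[x^{<l}]_\theta,t),\\
b_l(s)=h([\xi^l]_s\mid[\xi^{<l}]_\theta),\qquad c_l(s)=h([\zeta^l]_s\mid[\zeta^{>l}]_\theta).
\end{gather*}
These functions are nondecreasing and $1$-Lipschitz, and they vanish at $0$. By the chain rule,
\begin{equation}\label{sumF}
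\sum_lb_l(\theta)=\sum_lc_l(\theta)=F\theta .
\end{equation}
We prove two rules, valid wherever the derivatives involved exist.

\medskip
\noindent\textbf{Rule 1.} \emph{If $T>0$ and $b_l'(s)>0$, then $a_l'(s)\ge\min\{1,\,b_l'(s)+T\}$.}

Let $p^l=x_\xi\cdot e_l=x^l+2t\xi^l$. We apply Lemma \ref{planar} with
\begin{gather*}
\cF=([p^{<l}]_\theta,[\xi^{<l}]_\theta,[p^l]_s,[\xi^l]_s),\qquad\Xi=t,\qquad C=-2t,\\
A=\delta^{-s}(p^l-[p^l]_s),\qquad B=\delta^{-s}(\xi^l-[\xi^l]_s).
\end{gather*}
Since $t$ is independent of $(x_\xi,\xi)$, the independence hypothesis holds and $h([C]_r\mid\cF)=Tr$. Given $t$, we may replace each $p^m$ by $x^m$ in $\cF$ and in $(A,B)$, up to equivalence. As $z$ and $\xi$ are independent,
\begin{align*}
h([A]_r,[B]_r\mid\cF)&\ge h([A]_r,[B]_r\mid\cF,t)\\
&=a_l(s+r)-a_l(s)+b_l(s+r)-b_l(s).
\end{align*}
Given $(\cF,t)$, the variable $[A+CB]_r$ is equivalent to $[x^l]_{s+r}$, so its entropy is at most $a_l(s+r)-a_l(s)$. The lemma gives
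\[
a_l'\ge\min\{a_l'+b_l',\ \tfrac12(a_l'+b_l'+T),\ 1\}
\]
at $s$, which is the rule.

\medskip
\noindent\textbf{Rule 2.} \emph{If $Y<1$, $s+s'<\theta$, $a_l'(s)>0$ and $c_l'(s')>0$, then $a_l'(s)+c_l'(s')\le Y$.}

Put $x_*=(t,[x^{<l}]_\theta,[x^l]_s)$, $\zeta_*=([\zeta^{>l}]_\theta,[\zeta^l]_{s'})$ and
\[
W=y+x\cdot\omega_0+x^l[\zeta^l]_{s'}+\sum_{m>l}x^m[\zeta^m]_\theta .
\]
Then
\begin{equation}\label{W}
y_\xi=W+(x^l-[x^l]_s)(\zeta^l-[\zeta^l]_{s'})+K+O(\delta^{\theta-o(1)}),
\end{equation}
where $K=[x^l]_s(\zeta^l-[\zeta^l]_{s'})+\sum_{m<l}[x^m]_\theta\zeta^m+t|\xi|^2$ is a function of $(\xi,x_*)$. We apply Lemma \ref{planar} with
\begin{gather*}
\cF=(\zeta_*,x_*,[W]_{s+s'}),\qquad\Xi=\xi,\qquad C=\delta^{-s'}(\zeta^l-[\zeta^l]_{s'}),\\
A=\delta^{-s-s'}(W-[W]_{s+s'}),\qquad B=\delta^{-s}(x^l-[x^l]_s).
\end{gather*}
Here $\zeta_*$ is a function of $\xi$, while $A$, $B$ and $\cF$ are functions of $(z,\zeta_*)$. Therefore
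\[
I([A]_r,[B]_r;\xi\mid\cF)\le I(z;\xi\mid\zeta_*)=0,
\]
and
\[
h([C]_r\mid\cF)\ge h([\zeta^l]_{s'+r}\mid\zeta_*,z)=c_l(s'+r)-c_l(s').
\]
Let $s+s'+r\le\theta$. By \eqref{W}, given $(\xi,x_*)$,
\begin{itemize}
\item $\cF$ is equivalent to $[y_\xi]_{s+s'}$;
\item $(\cF,[A+CB]_r)$ is equivalent to $[y_\xi]_{s+s'+r}$;
\item $(\cF,[A]_r,[B]_r)$ is equivalent to $([y_\xi]_{s+s'+r},[x^l]_{s+r})$.
\end{itemize}
Recall that $y_\xi$ is independent of $(x,t)$ given $\xi$, and that $z$ is independent of $\xi$. Hence
\begin{gather*}
h([A+CB]_r\mid\xi,\cF)=Yr,\\
h([A]_r,[B]_r\mid\cF)\ge h([A]_r,[B]_r\mid\xi,\cF)=Yr+a_l(s+r)-a_l(s).
\end{gather*}
The lemma gives
\[
Y\ge\min\{Y+a_l'(s),\ \tfrac12(Y+a_l'(s)+c_l'(s')),\ 1\},
\]
which is the rule.

\medskip
\noindent\emph{Proof of (i) and (ii).} Use the standard basis, with $\omega_0=0$ and $\theta=1$. Then $\sum_la_l(1)=S$. If $T>0$, Rule 1 gives $a_l'\ge b_l'$ almost everywhere, so $S\ge F$. If $Y<1$, Rule 2 gives $a_l'(s)+c_l'(s')\le1$ whenever $s+s'<1$. Integrate along $s+s'=1-\e$, let $\e\to0$, and sum in $l$. This gives $S+F\le n$.

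\medskip
\noindent\emph{Proof of (iii).} If $F=0$, the left side is at most $2\le n/2$. So assume that $F>0$. We build a frame out of values of $\xi$, so that no coordinate $x^l$ has full dimension.

For a typical value $\omega$ of $\xi$, let $Z(\omega)$ be the set of compatible values of $z$. By (E3), $z\in Z(\omega)$ with probability $\delta^{o(1)}$. By (E2), the function $[y_\omega]_s$ takes at most $\delta^{-Ys-o(1)}$ values on $Z(\omega)$, for each $s$. By (E1), conditioning on $z\in Z(\omega)$ preserves \eqref{hypa} and \eqref{hypb}.

Choose a typical $\omega_0$ and condition on $z\in Z(\omega_0)$. Suppose that $\omega_0,\dots,\omega_k$ have been chosen, and let $D$ be the distance from $\xi$ to their affine span. By pigeonholing we may assume that $\max\{D,\delta\}=\delta^{2\theta+o(1)}$ for a constant $\theta\in[0,\frac12]$. If $\theta>0$, stop. Otherwise choose a typical value $\omega_{k+1}$, condition on $z\in Z(\omega_{k+1})$, and continue. The process stops with $k\le n$. The vectors $e_l=\omega_l-\omega_0$ then form a frame.

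We claim that in this frame
\begin{equation}\label{unsat}
a_l'\le Y .
\end{equation}
Indeed, $h([y_{\omega_i}]_s)\le Ys$ for each $i$, and $([y_{\omega_i}]_s,[x]_s,[t]_s)$ determines $[z]_s$. By \eqref{marg}, it follows that $h([y_{\omega_i}]_s)=Ys$ and that $y_{\omega_i}$ is independent of $(x,t)$. Since $x^l=y_{\omega_l}-y_{\omega_0}-t(|\omega_l|^2-|\omega_0|^2)$,
\begin{align*}
a_l(s+r)-a_l(s)&\le h([x^l]_{s+r}\mid[x^l]_s,t)=h([x^l]_{s+r}\mid[x^l]_s,t,[y_{\omega_0}]_1)\\
&\le h([y_{\omega_l}]_{s+r}\mid[y_{\omega_l}]_s)=Yr .
\end{align*}
This proves \eqref{unsat}.

Put $q=Y-T<1$. Since $Y<1$, Rule 1 and \eqref{unsat} give $b_l'+T\le a_l'\le Y$ wherever $b_l'>0$. As $F>0$, we have $q>0$, and $a_l'\ge(Y/q)\,b_l'$ almost everywhere. Rule 2 and \eqref{unsat} give $c_l'(s')\le1-a_l'(s)/Y$ whenever $s+s'<\theta$. Integrating as before and using \eqref{sumF}, we find
\[
F\theta\le k\theta-\frac1Y\sum_la_l(\theta)\le n\theta-\frac{F\theta}{q}.
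\]
Thus $F\le nq/(1+q)$. Since $n\ge4$,
\[
\frac n2-F\ge\frac{n(1-q)}{2(1+q)}\ge1-q=T+(1-Y).\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{inc}}\label{sec:global}

Suppose that the proposition fails for some $\kappa,\lambda$ along a sequence with $R\to\infty$ and $\e\to0$. Then $1\le\gamma\le R^{O(1)}$. Take $\delta=1/R$, and write $\lg N=\lim\log N/\log R$. Choose $(z,P)$ uniformly from $\cI$, put $\xi=\xi_P$, and apply (E1). We will show that
\begin{equation}\label{goal}
2\lg\#\cI-\lg\#X-\lg\#\PP-\lg\gamma-\frac n2\le O_n(\kappa).
\end{equation}
This is a contradiction if $C_n$ is large enough.

\subsection*{Cells}
Call $(u;w,v,l)$ \emph{admissible} if $u\ge0$, $v\le w+u$ and $l\le v+u$. The corresponding \emph{cell} is the variable
\[
\langle u;w,v,l\rangle=\big(\omega,[y_\omega]_{-w},[x_\omega]_{-v},[t]_{-l}\big),\qquad\omega=[\xi]_u .
\]
By \eqref{shift} and admissibility, the box $\{|y_\omega|\le R^w,\,|x_\omega|\le R^v,\,|t|\le R^l\}$ changes only by a bounded factor when $\omega$ moves by $O(R^{-u})$. So every cell may be described in the coordinates $y_\xi,x_\xi,t$.

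It follows that a cell determines every coarser cell, meaning one with smaller $u$ and larger $w,v,l$. Two cells together are equivalent to the cell with the finer of each parameter. Adjoining $[\xi]_{u'}$ with $u'\ge u$, or $[t]_{-l'}$ with $l'\le l$, replaces $u$ by $u'$, or $l$ by $l'$. The entropy of a cell is Lipschitz in its parameters, and by (E1) we may assume that all cells are uniform.

On the triangle $u,w\ge0$, $w+2u\le1$, put
\[
C(u,w)=\langle u;w,w+u,w+2u\rangle,\qquad E(u,w)=h(C(u,w)).
\]
Thus $C(u,w)$ records a plank with sides $R^w,R^{w+u},R^{w+2u}$, together with its direction. The cell $C(0,0)$ is equivalent to $z$, and $C(\frac12,0)$ is equivalent to $P$. We also write $\widetilde C(u,l)=C(u,l-2u)$.

We measure branching in direction and in time by
\begin{align*}
\phi(u,w)&=\sup\sum_ih\big([\xi]_{u_{i+1}}\mid C(u_i,w)\big),&0&=u_0<\dots<u_N=u,\\
\psi(u,l)&=\inf\sum_ih\big([t]_{-l_i}\mid\widetilde C(u,l_{i+1})\big),&l&=l_0<\dots<l_N=1.
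\end{align*}
Since $C(u_i,w)$ and $[\xi]_{u_{i+1}}$ determine $C(u_{i+1},w)$, refining a partition increases the first sum. Since $\widetilde C(u,l_i)$ determines $\widetilde C(u,l_{i+1})$ and $[t]_{-l_i}$, refining decreases the second sum. So the increments of $\phi$ in $u$, and of $\psi$ in $l$, are given by the same formulas on subintervals. In particular:
\begin{itemize}
\item $\phi(u+s,w)-\phi(u,w)$ lies in $[0,ns]$ and is nondecreasing in $w$;
\item $\psi(u,l-s)-\psi(u,l)$ lies in $[0,s]$ and is nonincreasing in $u$.
\end{itemize}
The chain rule gives
\begin{gather}
h([\xi]_{u+s}\mid C(u,w))\le\phi(u+s,w)-\phi(u,w)\le h([\xi]_{u+s}\mid C(u,w+2s)),\label{phi}\\
h([t]_{s-l}\mid\widetilde C(u+s,l))\le\psi(u,l-s)-\psi(u,l)\le h([t]_{s-l}\mid\widetilde C(u,l)).\label{psi}
\end{gather}
For the upper bound in \eqref{phi}, note that $C(u',w)$ determines $C(u,w+2s)$ when $u\le u'\le u+s$. For the lower bound in \eqref{psi}, note that $\widetilde C(u+s,l)$ and $[t]_{-l'}$ determine $\widetilde C(u,l')$ when $l-s\le l'\le l$.

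\subsection*{Generic points}
The function $E$ is Lipschitz, and $\phi,\psi$ are monotone in each variable. Hence all three are differentiable almost everywhere; see \cite{CC} for the monotone case. Call an interior point $(u,w)$ \emph{generic} if $E$ and $\phi$ are differentiable at $(u,w)$ and $\psi$ is differentiable at $(u,w+2u)$. At such a point define $F,T,S,Y$ by
\begin{equation}\label{derivs}
F=\partial_u\phi,\quad T=-\partial_l\psi,\quad\partial_uE=F-S-2T,\quad\partial_wE=-(Y+S+T).
\end{equation}

\begin{lemma}\label{generic}
Let $(u_0,w_0)$ be generic, and put $v_0=w_0+u_0$, $l_0=w_0+2u_0$. For admissible parameters within $O(\eta)$ of $(u_0;w_0,v_0,l_0)$, we have as $\eta\to0$
\begin{multline}\label{linear}
h(\langle u;w,v,l\rangle)=E(u_0,w_0)+F(u-u_0)\\
-Y(w-w_0)-S(v-v_0)-T(l-l_0)+o(\eta).
\end{multline}
Moreover, $Y,S,T,F$ satisfy (i)--(iii) of Proposition \ref{local}.
\end{lemma}

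\begin{proof}
For the cells $C(u,w)$, formula \eqref{linear} is the differentiability of $E$.

By \eqref{phi}, $h([\xi]_{u+s}\mid C(u,w))=Fs+o(\eta)$ for nearby $(u,w)$ and $s=O(\eta)$. Every nearby cell with first parameter $u$ lies between two nearby cells $C(u,w')$ and $C(u,w'')$. So increasing $u$ by $s$ adds $Fs+o(\eta)$ to the entropy of any nearby cell.

Likewise, every nearby cell with last parameter $l$ lies between two nearby cells $\widetilde C(u',l)$ and $\widetilde C(u'',l)$. By \eqref{psi}, decreasing $l$ by $s$ adds $Ts+o(\eta)$.

These two operations lead from both $\langle u;w,v,l\rangle$ and $C(v-w,w)$ to the cell $\langle u;w,v,\min\{l,2v-w\}\rangle$. This proves \eqref{linear}.

Now condition on a typical value $(\omega,y_0,x_0,t_0)$ of $C(u_0,w_0)$, and put
\begin{gather*}
\xi'=R^{u_0}(\xi-\omega),\qquad y'=R^{-w_0}(y_\omega-y_0),\\
x'=R^{-v_0}(x_\omega-x_0),\qquad t'=R^{-l_0}(t-t_0).
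\end{gather*}
These variables are bounded. By \eqref{shift}, $y'_{\xi'}$ and $x'_{\xi'}$ differ from $R^{-w_0}y_\xi$ and $R^{-v_0}x_\xi$ by functions of $\xi$. Use $R^{-\eta}$ as the new value of $\delta$, and round $z'=(y',x',t')$ and $\xi'$ to this scale. For $i,j,k,m\in[0,1]$, the variables
\[
[\xi']_i,\qquad z',\qquad\big(\xi',[y'_{\xi'}]_j,[x'_{\xi'}]_k,[t']_m\big)
\]
are equivalent, respectively, to the admissible cells
\begin{gather*}
\langle u_0+i\eta;w_0,v_0,l_0\rangle,\qquad\langle u_0;w_0-\eta,v_0-\eta,l_0-\eta\rangle,\\
\langle u_0+\eta;w_0-j\eta,v_0-k\eta,l_0-m\eta\rangle .
\end{gather*}
The pair $(z',\xi')$ is the case $j=k=m=1$ of the third. By (E2) and \eqref{linear}, these variables are uniform, and \eqref{hypa} and \eqref{hypb} hold up to errors that tend to $0$ with $\eta$. Let $\eta\to0$ sufficiently slowly as $R\to\infty$. We obtain a sequence to which Proposition \ref{local} applies.
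\end{proof}

By the monotonicity of the increments of $\psi$, the quantity $T$ is nonincreasing in $u$ along each line $w+2u=l$. The next lemma is the substitute for $Y$. Put
\[
\widehat Y=Y+2\,\partial_w\phi\ge Y .
\]

\begin{lemma}\label{mono}
If $(u_1,w)$ and $(u_2,w)$ are generic and $u_1<u_2$, then $Y(u_1,w)\le\widehat Y(u_2,w)$.
\end{lemma}

\begin{proof}
For small $\eta>0$ put
\[
D_1(u)=\langle u+\eta;w,w+u,w+2u\rangle,\qquad D_2(u)=\langle u+\eta;w-\eta,w+u,w+2u\rangle,
\]
and let $G(u)=h(D_2(u)\mid D_1(u))$. By \eqref{linear}, $G(u_i)=\eta\,Y(u_i,w)+o(\eta)$.

Let $0<s\le\eta^2$ and $\xi^+=[\xi]_{u+\eta+s}$. The pair $(D_1(u),\xi^+)$ determines $D_1(u+s)$, and $D_1(u)$ and $D_2(u+s)$ together determine $D_2(u)$. Hence $h(D_2(u)\mid D_1(u),\xi^+)\le G(u+s)$, and therefore
\[
G(u)\le G(u+s)+h(\xi^+\mid D_1(u))-h(\xi^+\mid D_2(u)).
\]
The cell $D_1(u)$ is finer than $C(u+\eta,w)$, and $D_2(u)$ is coarser than $C(u+\eta,w-2\eta)$. Put $w'=w-2\eta-2\eta^2$. By \eqref{phi}, the difference of the last two terms is at most the increment of $\phi(\cdot,w)-\phi(\cdot,w')$ over $[u+\eta,u+\eta+s]$. Summing from $u_1$ to $u_2$, and using that $\phi$ is nondecreasing in $w$, we get
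\[
G(u_1)\le G(u_2)+\phi(u_2+\eta,w)-\phi(u_2+\eta,w').
\]
Divide by $\eta$ and let $\eta\to0$.
\end{proof}

\subsection*{The potential}
Define
\[
J(u,w)=h(z)-\lg\gamma-\alpha w-E(u,w)+2\phi(u,w)-nu .
\]
A value of $C(0,w)$ confines $z$ to $\lesssim\gamma R^{\alpha w}$ points of $X$, each of probability at most $R^{-h(z)+o(1)}$. Hence
\begin{equation}\label{base}
J(0,w)\le0 .
\end{equation}
At the opposite corner, $E(\frac12,0)\le\lg\#\PP$. Since $(z,\xi)$ determines $P$, \eqref{phi} gives
\[
\phi(\tfrac12,0)\ge h(\xi\mid z)=\lg\#\cI-h(z).
\]
As $h(z)\le\lg\#X$, the left side of \eqref{goal} is at most $J(\frac12,0)$. So it remains to prove that $J(\frac12,0)\le O_n(\kappa)$.

We pass to the coordinates $0\le w\le l\le1$, and write $\widetilde J(l,w)=J(\frac{l-w}2,w)$. From \eqref{derivs} and $2\alpha=n+2$, at generic points
\begin{equation}\label{dJ}
2\,\partial_l\widetilde J=S+F+2T-n,\qquad2\,\partial_w\widetilde J=S-F-2(1-\widehat Y).
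\end{equation}

For each $l$, let $w_*(l)\in[0,l]$ be the smallest number such that $T>0$ at almost every point $(l,w)$ with $w_*(l)<w<l$. For each $w$, let $l_*(w)\in[w,1]$ be the largest number such that $Y<1$ at almost every point $(l,w)$ with $w<l<l_*(w)$. Put
\[
\cA=\{w>w_*(l)\},\qquad\cB=\{l<l_*(w)\}.
\]
Almost everywhere outside $\cA$ we have $T=0$, by monotonicity. Almost everywhere outside $\cB$ we have $\widehat Y\ge1$, by Lemma \ref{mono}. The three parts of Proposition \ref{local} now apply, one to each of three regions:
\begin{align*}
\text{on }\cA\setminus\cB:&\quad2\,\partial_w\widetilde J\ge S-F\ge0,\\
\text{on }\cB\setminus\cA:&\quad2\,\partial_l\widetilde J=S+F-n\le0,\\
\text{on }\cA\cap\cB:&\quad\partial_w\widetilde J-\partial_l\widetilde J=\tfrac n2-F-T-(1-\widehat Y)\ge0 .
\end{align*}
Let $\widetilde J_+=\max\{\widetilde J,0\}$. Its partial derivatives agree almost everywhere with those of $\widetilde J$ where $\widetilde J>0$, and vanish almost everywhere else. Thus
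\begin{equation}\label{div}
\iint_{\cA}\partial_w\widetilde J_+\,dw\,dl\ \ge\ \iint_{\cB}\partial_l\widetilde J_+\,dl\,dw .
\end{equation}

By \eqref{base}, $\widetilde J_+$ vanishes on the diagonal $l=w$. For fixed $w$ it is Lipschitz in $l$, so the inner integral on the right of \eqref{div} equals $\widetilde J_+(l_*(w),w)\ge0$. For fixed $l$, the function $\widetilde J_++Cw$ is nondecreasing in $w$ for some constant $C$, because $\phi$ is Lipschitz in $u$ and nondecreasing in $w$. So the inner integral on the left is at most $-\widetilde J_+(l,w_*(l))$. We conclude that
\begin{equation}\label{entry}
\widetilde J(l,w_*(l))\le0\qquad\text{for almost every }l .
\end{equation}

Finally we use the two-ends condition. Let $Q$ be the lattice cube of side $R^{1-\kappa}$ containing $z$. By \eqref{twoends}, $h(P,Q)\ge\lg\#\PP+\lambda$, so $h(Q\mid P)\ge\lambda$. Since $P$ and $[t]_{\kappa-1}$ determine $Q$, \eqref{psi} gives
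\[
\psi(\tfrac12-\kappa,1-\kappa)\ge h\big([t]_{\kappa-1}\mid C(\tfrac12,0)\big)\ge\lambda>0 .
\]
The function $\psi(\frac12-\kappa,\cdot)$ is Lipschitz and vanishes at $1$. So its derivative is negative on a set of $l\in(1-\kappa,1)$ of positive measure. For such $l$, monotonicity gives $T>0$ at all generic points with $u\le\frac12-\kappa$, and hence $w_*(l)\le2\kappa$.

Choose one such $l$ for which \eqref{entry} holds. This gives a point $(u,w)$ within $O(\kappa)$ of $(\frac12,0)$ with $J(u,w)\le0$. Since $\phi$ is nondecreasing in $w$ and Lipschitz in $u$, and the other terms of $J$ are Lipschitz,
\[
J(\tfrac12,0)\le J(u,0)+O_n(\kappa)\le J(u,w)+O_n(\kappa)\le O_n(\kappa).
\]
This proves \eqref{goal}, and with it Proposition \ref{inc} and Theorem \ref{thm}. \qed

\end{document}
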